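\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}

\begin{document}

\title{Surface subgroups of random 2-dimensional complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Gromov's surface subgroup question for random 2-complexes $Y$ in the Linial--Meshulam model and find the sharp threshold at which surface subgroups appear. Let $\gamma_2=2.455\dots$ be the collapsibility constant. If $c>\gamma_2$ and
$$c/n\le p\le n^{-1+\epsilon_0},$$
where $\epsilon_0>0$ is an absolute constant, then with probability tending to one $\pi_1(Y)$ contains a quasiconvex subgroup isomorphic to the fundamental group of a closed hyperbolic surface. Below $\gamma_2/n$ the group is known to be free. We also prove a deterministic statement: a 2-complex with bounded edge degrees which is far from collapsible has a surface subgroup, provided that the girth of its links exceeds a constant times the double logarithm of their size.
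\end{abstract}

\section{Introduction}

Gromov asked whether every one-ended hyperbolic group contains the fundamental group of a closed surface of genus at least two. The answer is positive for closed hyperbolic 3-manifold groups, by Kahn and Markovic \cite{KM}. It is also positive for graphs of free groups with cyclic edge groups, by Wilton \cite{W}, following Calegari \cite{Cal} and Kim and Oum \cite{KO}. Calegari and Walker \cite{CW} answered it for random groups in the density model, where the number of generators is fixed and the relators are long. Their surfaces are assembled from long repeated subwords of relators.

Another standard source of random groups is the model $Y(n,p)$ of Linial and Meshulam \cite{LM}. A complex $Y\in Y(n,p)$ consists of the complete graph on $n$ vertices together with a random set of triangles, each present independently with probability $p$. Here no long subwords are available. Babson, Hoffman and Kahle \cite{BHK} proved that $\pi_1(Y)$ is hyperbolic for $p\le n^{-1/2-\epsilon}$.

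For $p=c/n$ two constants are important. Up to a few tetrahedra, $Y$ collapses to a graph when $c<\gamma_2\approx2.455$, and it does not when $c>\gamma_2$; see \cite{ALLM}, \cite{AL}. Linial and Peled \cite{LP} showed that real 2-cycles not generated by tetrahedra appear only at $c_2\approx 2.754$.

Costa and Farber \cite{CF} proved that for $p\ll n^{-46/47}$ the complex becomes aspherical when a face is removed from each tetrahedron. They deduced that $\pi_1(Y)$ has cohomological dimension two when $c>3$. Newman \cite{N} lowered $3$ to $c_2$, proved that $\pi_1(Y)$ is free for $c<\gamma_2$, and asked what the group is like between the two constants.

These results do not produce surface subgroups, and we know of no published result which does so for any $p$. Our Theorem \ref{main} shows that surface subgroups are present as soon as $c>\gamma_2$. In particular they appear while the group still has no rational homology in degree two.

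The method starts from the main idea of \cite{CF}. There Euler's formula forces three nearby vertices of small degree in every triangulated sphere, and the image of such a patch under a map without folds is too dense to occur in $Y$. We apply this idea to discs. The conclusion becomes that all positive curvature lies on the boundary (Theorem \ref{list}). This turns the $\pi_1$-injectivity of a surface into a condition on each vertex link separately (Lemma \ref{inj}).

To meet that condition we write the law of the non-backtracking walk in each link \emph{exactly} as a combination of cycles without short cuts. These cycles are then used to glue triangulated annuli together. Building surfaces from solutions of linear gluing equations is an idea of \cite{Cal}, \cite{KO}, \cite{W}, and the use of evenly distributed pieces is in the spirit of \cite{KM}.

\section{The main results}

Complexes are finite, simplicial and at most 2-dimensional, unless stated otherwise. We write $f_i(X)$ for the number of $i$-simplexes and call 2-simplexes faces. A set of faces is identified with the subcomplex it spans. The \emph{degree} of an edge is the number of faces containing it, and an edge of degree one is \emph{free}. The \emph{link} $L_X(v)$ is the graph on the neighbours of $v$ in which $ab$ is an edge when $vab$ is a face. Thus the degree of $a$ in $L_X(v)$ is the degree of the edge $va$. A \emph{tetrahedron} is the boundary of a 3-simplex.

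A \emph{surface subgroup} is a subgroup isomorphic to the fundamental group of a closed orientable surface of genus at least two. In a hyperbolic group, undistorted subgroups are the same as quasiconvex ones. We write a.a.s.\ for ``with probability tending to 1 as $n\to\infty$''.

\begin{definition}
A \emph{core} is a nonempty set of faces with no free edge. A set of faces is \emph{collapsible} if it contains no core. Equivalently, its faces can be deleted one by one so that each has a free edge when it is deleted. A complex $X$ is \emph{$\delta$-resilient} if a core remains after any $\delta f_2(X)$ or fewer faces are deleted.
\end{definition}

The collapsibility constant is
\begin{equation}\label{gamma}
\gamma_2=\min_{0<x<1}\frac{-\log(1-x)}{x^2}=2.455\dots
\end{equation}

\begin{theorem}\label{main}
There is an absolute constant $\epsilon_0>0$ with the following property. Let $c>\gamma_2$ and
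$$c/n\le p\le n^{-1+\epsilon_0}.$$
Then for $Y\in Y(n,p)$ the group $\pi_1(Y)$ contains a quasiconvex surface subgroup, a.a.s. Moreover, for some $\delta=\delta(c)>0$, a.a.s.\ every complex obtained from $Y$ by deleting at most $\delta n^2$ faces has an undistorted surface subgroup in its fundamental group.
\end{theorem}

For $p=c/n$ with $c<\gamma_2$ the group $\pi_1(Y)$ is a.a.s.\ free \cite[Theorem 1]{N}, so it has no surface subgroup. Hence $\gamma_2/n$ is the sharp threshold, and Gromov's question has a positive answer for these groups on both sides of it. As a by-product, $\pi_1(Y)$ is not free in the interval left open in \cite{N}. Theorem \ref{main} does not cover the window $np\to\gamma_2$, nor the range $n^{-1+\epsilon_0}<p<n^{-1/2}$.

The same construction gives a result in which no randomness or expansion is assumed.

\begin{theorem}\label{det}
For all $\delta\in(0,1)$ and $\Delta\ge2$ there is a constant $C$ such that the following holds for every $m\ge16$. Let $X$ be a connected $\delta$-resilient 2-complex with edge degrees at most $\Delta$. If every link has at most $m$ vertices and girth at least $C\log\log m$, then $\pi_1(X)$ contains an undistorted surface subgroup.
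\end{theorem}

A collapsible set has no more faces than edges. So, for example, every 2-complex whose edges have average degree at least $4$ is $\frac15$-resilient.

\section{A combinatorial reduction of Theorem \ref{main}}

We state three results, proved in the later sections, and deduce Theorems \ref{main} and \ref{det} from them.

A \emph{diagram} over a complex $Z$ is a finite contractible planar cell complex $D$ whose 2-cells are triangles, with a map to $Z$ taking each cell homeomorphically onto a simplex. It is \emph{reduced} if no two triangles with a common edge have the same image. Every null-homotopic closed edge path is the boundary path of a diagram, and such a diagram with the fewest triangles is reduced \cite{MW}. In a reduced diagram, consecutive triangles around a vertex trace a non-backtracking walk in a link of $Z$. In particular, interior vertices have degree at least three.

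\begin{definition}
A complex $Z$ has \emph{property (N)} if in every reduced diagram over $Z$ one can assign angles $\ge\pi/8$ to the corners of the triangles so that the sum is $\pi$ in each triangle and at least $2\pi$ around each interior vertex.
\end{definition}

Let $\LL$ be the finite list of complexes which are unions of at most $45$ faces and have more faces than vertices.

\begin{theorem}\label{list}
A complex containing no tetrahedron and no member of $\LL$ has property (N).
\end{theorem}

\begin{definition}
A subgraph $H$ of a graph $G$ is \emph{convex} if every non-backtracking walk in $G$ with at most $8$ edges and with both ends in $H$ is contained in $H$.
\end{definition}

\begin{theorem}\label{crit}
For all $\delta\in(0,1)$ and $\Delta\ge2$ there is $\theta>0$ with the following property. Let $Z$ be a connected complex with property (N), and let $X\subset Z$ be a $\delta$-resilient set of faces whose edges have degree at most $\Delta$ in $X$. Suppose that $m\ge16$, $\Lambda\ge1$ and an integer $g$ satisfy the following, for every vertex $v$:
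\begin{enumerate}
\item[(a)] $L_X(v)$ has at most $m$ vertices, and balls of radius $8$ in $L_Z(v)$ have at most $\Lambda$ vertices;
\item[(b)] every non-backtracking walk in $L_X(v)$ with between $1$ and $g$ edges is a simple path which is convex in $L_Z(v)$;
\item[(c)] $\theta g\ge\log\Lambda+\log\log m$.
\end{enumerate}
Then $\pi_1(Z)$ contains an undistorted surface subgroup.
\end{theorem}

\begin{theorem}\label{res}
For every $c>\gamma_2$ there is $\varepsilon\in(0,1)$ such that a.a.s.\ $Y\in Y(n,c/n)$ still contains a core after any $\varepsilon n^2$ or fewer faces are deleted.
\end{theorem}

Newman \cite{N} attributes a remark to this effect to \cite{LP2}. We need deletions which depend on $Y$ in an arbitrary way, and give a full proof in \S\ref{secres}.

We use the standard local description of $Y(n,c/n)$; see \cite{ALLM}, \cite{LP}. The \emph{Poisson tree} is grown from a root face with three edges. Every edge has an independent Poisson$(c)$ number of child faces, and every child face has two new child edges. Consider a property of a face determined by a ball of fixed radius in the edge--face incidence graph. The proportion of faces of $Y$ with this property converges in probability to its probability at the root of the Poisson tree. Also $f_2(Y)=(c/6+o(1))n^2$, a.a.s.

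\begin{proof}[Proof of Theorem \ref{det}]
Take $Z=X$ and $\Lambda=(\Delta+1)^8$, and let $g=\lceil C\log\log m\rceil-9$. For large $C$ the links have girth at least $6$, so the angles $\pi/3$ give property (N). A connected subgraph of a link with at most $g+8$ edges is a tree, which gives (b). Condition (c) holds for large $C$, and Theorem \ref{crit} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to prove the statement for $\gamma_2<c\le3$ with an exponent $\epsilon=\epsilon(c)$. Indeed, we can then take $\epsilon_0=\epsilon(3)$, using the case $c=3$ when $p\ge3/n$ and the exponent $\epsilon(c)$ when $c/n\le p<3/n$.

Couple $Y$ with a subcomplex $Y_0\in Y(n,c/n)$. Let $\delta=\varepsilon/4$, with $\varepsilon$ from Theorem \ref{res}. By the local description we can fix $\Delta$ so that a.a.s.\ at most $\delta n^2$ faces of $Y_0$ have an edge of degree greater than $\Delta$ in $Y_0$. Let $\theta$ be given by Theorem \ref{crit}, and put
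$$\epsilon=\min\Big(\frac1{100},\frac{\theta}{200}\Big),\qquad m=n,\qquad \Lambda=n^{17\epsilon},\qquad g=\Big\lfloor\frac{\log n}{10}\Big\rfloor .$$
Then (c) holds for large $n$.

The expected number of copies of a member of $\LL$ in $Y$ is at most $n^{-1+45\epsilon}$, so a.a.s.\ there are none. In particular no two tetrahedra share a face, since their union would have $5$ vertices and $7$ faces. By Chernoff's bound, a.a.s.\ all edge degrees in $Y$ are at most $n^{2\epsilon}$. So balls of radius $8$ in the links have at most $\Lambda$ vertices.

Call a cycle in $L_Y(v)$ \emph{short} if it has at most $g+8$ edges, of which at most $8$ lie outside $L_{Y_0}(v)$. The expected number of vertices on short cycles in one link is at most
$$\sum_{j\le g+8} j\,(j+1)^8\,3^j\,(np)^8\le n^{1/8+8\epsilon}.$$
So a.a.s.\ the total over all links is at most $n^{5/4}$. Call a face \emph{spoiled} if it has an edge $vz$ with $z$ within distance $8$ of a short cycle in $L_Y(v)$. There are at most $n^{5/4}\Lambda n^{2\epsilon}=o(n^2)$ spoiled faces. All faces of tetrahedra are spoiled.

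Assume all these events, and let $Y'$ be obtained from $Y$ by deleting at most $\delta n^2$ faces. Form $Z$ by deleting one face from each tetrahedron of $Y'$. Then $\pi_1(Z)=\pi_1(Y')$, and $Z$ has property (N) by Theorem \ref{list}.

Let $X\subset Z$ consist of the unspoiled faces of $Y_0\cap Y'$ whose edges all have degree at most $\Delta$ in $Y_0$. It omits at most $3\delta n^2$ faces of $Y_0$, and $f_2(X)\le n^2$. So $X$ is $\delta$-resilient by Theorem \ref{res}. Condition (a) has already been checked.

To check (b), let $\alpha$ be a non-backtracking walk in $L_X(v)$ with between $1$ and $g$ edges. Let $\beta$ be a non-backtracking walk in $L_Z(v)$ with at most $8$ edges and with ends on $\alpha$. A cycle in $\alpha\cup\beta$ would be short and would spoil a face of $\alpha$. So $\alpha\cup\beta$ is a tree, whence $\alpha$ is a simple path and $\beta\subset\alpha$.

Theorem \ref{crit} now gives an undistorted surface subgroup of $\pi_1(Y')$. For $Y'=Y$ it is quasiconvex, because $\pi_1(Y)$ is a.a.s.\ hyperbolic \cite{BHK}.
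\end{proof}

\section{Local structure of reduced diagrams}

Call a vertex of a diagram \emph{light} if it is interior and has degree at most $15$. A \emph{light triple} consists of a light vertex $y$ and two edges $yx$, $yz$ leading to light vertices, at distance one or two in the cyclic order around $y$. The next lemma follows the count of free edges in \cite[\S5]{CF}.

\begin{lemma}\label{triple}
If $Z$ contains no tetrahedron and no member of $\LL$, then no reduced diagram over $Z$ contains a light triple.
\end{lemma}

\begin{proof}
Suppose there is one. Let $K\subset Z$ be the image of the triangles containing $x$, $y$ or $z$. It is connected and has $f\le45$ faces.

In a core every vertex lies in at least three faces. So a core has at least as many faces as vertices, with equality only for a disjoint union of tetrahedra. Hence $K$ contains no core. Thus $K$ collapses to a graph and $\chi(K)\le1$.

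Since the diagram is reduced, the image of an edge at $x$, $y$ or $z$ is not free in $K$. So each face of $K$ has at most one free edge, and the images of the triangles containing $yx$ or $yz$ have none. These include three consecutive triangles around $y$. Their images are distinct, because a non-backtracking walk of length three in a simple graph has distinct edges.

Thus $K$ has at most $f-3$ free edges, and $3f\ge2f_1(K)-(f-3)$. It follows that
$$f_0(K)=\chi(K)+f_1(K)-f\le f-\tfrac12 .$$
So $K\in\LL$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{list}]
Consider a reduced diagram. By Lemma \ref{triple} a triangle has at most two light vertices. Two interior vertices of degree three cannot be adjacent, since their stars would map onto a tetrahedron.

A triangle without light vertices gets the angles $\pi/3$. In any other triangle, each vertex which is not light gets $\pi/8$. If there is one light vertex, it gets $3\pi/4$. If there are two, they get $7\pi/16$ each, unless one has degree three; then that one gets $5\pi/8$ and the other gets $\pi/4$.

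An interior vertex which is not light receives at least $16\cdot\pi/8=2\pi$. Now let $y$ be light of degree $d$, and suppose $j$ of its edges lead to light vertices. By Lemma \ref{triple} we have $j\le d/3$, and exactly $2j$ triangles at $y$ have a second light vertex.

If $d=3$, then $y$ receives $9\pi/4$ when $j=0$ and $2\pi$ when $j=1$. If $d\ge4$, it receives at least
$$(d-2j)\frac{3\pi}4+2j\,\frac\pi4=\frac{3\pi d}4-\pi j .$$
This is at least $2\pi$ for $d=4,5$, where $j\le1$. It is at least $5\pi d/12>2\pi$ for $d\ge6$.
\end{proof}

A \emph{convex surface} in $Z$ is a simplicial map $\varphi:S\to Z$ from a closed connected triangulated surface which takes each link $L_S(s)$ isomorphically onto a convex cycle in $L_Z(\varphi(s))$.

\begin{lemma}\label{inj}
If $Z$ has property (N) and $\varphi:S\to Z$ is a convex surface, then $\varphi_*:\pi_1(S)\to\pi_1(Z)$ is injective and its image is undistorted.
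\end{lemma}

\begin{proof}
Let $\alpha$ be an edge path in $S$, and let $\beta$ be an edge path in $Z$ homotopic to $\varphi\alpha$ relative to the endpoints. Choose $\alpha_0$ homotopic to $\alpha$ relative to the endpoints, and a diagram $D$ with boundary path $(\varphi\alpha_0)\beta^{-1}$. Make this choice so as to minimise first the number of triangles and then the length $|\alpha_0|$. Then $D$ is reduced; give it angles as in (N).

Suppose $D$ is not a point. Let $j(x)$ be the number of visits of the boundary path to a vertex $x$, and $a(x)$ the angle sum at $x$. Put $\kappa(x)=(2-j(x))\pi-a(x)$. Euler's formula gives the combinatorial Gauss--Bonnet identity $\sum_x\kappa(x)=2\pi$; see \cite{MW}. We have $\kappa(x)\le0$ unless $j(x)=1$, and $\kappa(x)\le\pi$ always.

Call $x$ \emph{marked} if $\beta$ visits it, endpoints included. We claim that
\begin{equation}\label{neg}
\kappa(x)\le-\pi/8\quad\text{if $x$ is unmarked and $j(x)=1$.}
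\end{equation}
Let $x$ lie in $r$ triangles, and let $s$ be the corresponding vertex of $\alpha_0$.

If $r=0$, then $\varphi\alpha_0$ backtracks at $s$. So does $\alpha_0$, as $\varphi$ is injective on links, and $\alpha_0$ can be shortened.

If $1\le r\le8$, the triangles at $x$ trace a non-backtracking walk in $L_Z(\varphi(s))$ with both ends on the convex cycle $\varphi(L_S(s))$. The walk therefore lies in this cycle. So its first triangle lifts to a face of $S$ containing the edge by which $\alpha_0$ enters $s$. Pushing $\alpha_0$ across that face removes a triangle from $D$.

Both cases contradict minimality. So $r\ge9$, which gives (\ref{neg}).

If $\beta$ is constant, only one vertex is marked and $\sum\kappa\le\pi$, which is impossible. So $D$ is a point. Thus a path in $S$ whose image is closed and null-homotopic is itself closed and null-homotopic. In particular $\varphi_*$ is injective.

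For general $\beta$ it follows that $\alpha_0$ visits no vertex of $D$ twice. Otherwise the subpath between the two visits would be closed and null-homotopic in $S$, and we could delete it together with the part of $D$ it encloses. So (\ref{neg}) applies to all unmarked boundary vertices. If there are $u$ of them, then $2\pi\le\pi(|\beta|+1)-\pi u/8$. Hence $|\alpha_0|\le u+|\beta|\le9|\beta|$, and the image is undistorted.
\end{proof}

\section{Proof of Theorem \ref{crit}}

We construct a convex surface of negative Euler characteristic. Put $\ell=\lceil2/\delta\rceil$. Condition (c) gives $g\ge1/\theta$, so we may assume $g\ge\max(24,\ell)$. By (b) the links of $X$ have girth greater than $g$. In this section $C$ denotes positive constants depending only on $\delta$ and $\Delta$.

Given $X'\subset X$, a \emph{fan} at $v$ is an oriented non-backtracking walk with three edges in $L_{X'}(v)$. Let $\Omega_v$ be the directed graph whose vertices are the fans at $v$. It has an arc $F\to F'$ whenever $F'$ starts where $F$ ends and the concatenation $FF'$ is non-backtracking. Put
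$$\omega=\frac{\delta}{12\Delta^2\log_2(m\Delta^3)} .$$

\subsection{Choosing a core}

The charging argument in the next lemma is the usual one for expander decompositions, as in \cite{KVV}.

\begin{lemma}\label{prune}
$X$ contains a core $X'$ such that, for every $v$:
\begin{enumerate}
\item[(1)] no path with $\ell$ edges in $L_{X'}(v)$ has all its vertices of degree two;
\item[(2)] in each connected component $\C$ of $\Omega_v$, every set $\T\subset\C$ is joined to its complement by at least $\omega\min(|\T|,|\C\setminus\T|)$ arcs, counted in both directions.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $X'=X$ and repeat the first applicable operation among the following.

If a face has a free edge, delete it. If a path violates (1), delete one of its faces. If a set $\T$ with $|\T|\le|\C|/2$ violates (2), delete a face of the initial fan of each arc between $\T$ and $\C\setminus\T$.

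After an operation of the second kind, the other faces of the path are removed by operations of the first kind. So the second kind occurs at most $f_2(X)/\ell\le\delta f_2(X)/2$ times.

For an operation of the third kind, charge $\omega$ to each fan of $\T$. The surviving fans of $\T$ now lie in components at most half as large as $\C$, and components never grow. So a fan is charged at most $\log_2(m\Delta^3)$ times. There are at most $6\Delta^2f_2(X)$ fans in all. Hence these operations delete at most $\delta f_2(X)/2$ faces.

By resilience, some core in $X$ avoids all faces deleted by operations of the second and third kinds. No face of this core can be the first of its faces to be deleted through a free edge. So the final set $X'$ is nonempty.
\end{proof}

\subsection{Cycles in the links}

Fix such a core $X'$. From now on, degrees refer to $X'$. For a fan $F=(a_0,a_1,a_2,a_3)$ at $v$ and an arc $F\to F'$ define
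\begin{equation}\label{mu}
w(F)=\frac1{(\deg(va_1)-1)(\deg(va_2)-1)},\qquad
\mu(F,F')=\frac{w(F)\,w(F')}{\deg(va_3)-1}.
\end{equation}
The fans with a given first edge have total $w$-weight $1$, and so do those with a given last edge. Hence the $\mu$-weight leaving $F$ and the $\mu$-weight entering $F$ both equal $w(F)$. Thus $\mu$ is a circulation on $\Omega_v$, with values in $[\Delta^{-5},1]$.

Call a directed cycle in $\Omega_v$ \emph{good} if its fans concatenate to a simple cycle which is convex in $L_Z(v)$.

\begin{lemma}\label{cycles}
If $\theta$ is small enough, then $\mu$ is a nonnegative rational combination of the arc indicator vectors of good cycles.
\end{lemma}

\begin{proof}
We work in one component $\C$ of $\Omega_v$. It is strongly connected, since it carries a positive circulation. Let $\mathcal K$ be the cone generated by its good cycles. Let $\B$ be the set of circulations $h$ on $\C$ with $|h-\mu|\le\mu/2$ on every arc. We shall show:
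\begin{equation}\label{approx}
\text{for each $h\in\B$ there is $\tilde h\in\mathcal K$ with $|\tilde h-h|\le h/5$ on every arc.}
\end{equation}

This implies the lemma. Suppose $\mu\notin\mathcal K$. Then some linear functional $\psi$ is nonnegative on $\mathcal K$ and negative at $\mu$. Let $z$ maximise $\psi$ on the symmetric set $\B-\mu$, and take $h=\mu-z$. Then $\tilde h-h\in\B-\mu$, so
$$\psi(\tilde h)\le\psi(h)+\psi(z)=\psi(\mu)<0,$$
a contradiction. Thus $\mu\in\mathcal K$. Since $\mu$ and the generators of $\mathcal K$ are rational, the coefficients can be taken rational.

\smallskip
\emph{Step 1: a Markov chain.} Fix $h\in\B$. Write $h(F)$ for the weight leaving $F$, and put $\|h\|=\sum_Fh(F)$. Let $P(F,F')=h(F,F')/h(F)$ and $Q=(I+P)/2$. Both chains have the stationary distribution $\nu(F)=h(F)/\|h\|$, and $\nu\ge1/(Cm)$.

The $h$-flows across a cut in the two directions are equal. So Lemma \ref{prune}(2) shows that the conductance of $Q$ is at least $\omega/(12\Delta^5)$.

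We use the following bound of Morris and Peres \cite{MP}, which does not require reversibility. An irreducible finite chain with holding probabilities at least $1/2$ and conductance $\Phi$ satisfies $|Q^t(x,y)/\nu(y)-1|\le\eta$ for all $x,y$, once $t\ge1+4\Phi^{-2}\log(1/(\eta\nu_{\min}))$. Hence there is an integer $1\le t_0\le C(\log m)^3$ with
\begin{equation}\label{mix}
0.9\,\nu(y)\le Q^t(x,y)\le1.1\,\nu(y)\qquad(t\ge t_0).
\end{equation}

We also need a bound at short times. Let $r_0=\lfloor g/12\rfloor$. By the girth condition, there is at most one directed path with $r_0$ arcs between two given fans. By Lemma \ref{prune}(1), among any $\ell$ consecutive steps of this path, one starts from a fan with more than one successor. Every arc has probability at least $\Delta^{-5}/3$, so such a step has probability at most $1-\Delta^{-5}/3$. Therefore
\begin{equation}\label{heat}
P^r(x,y)\le\max_{x'}P^{r_0}(x',y)\le C\exp(-g/C)\qquad(r\ge r_0).
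\end{equation}
The same holds for the time reversal of $P$.

\smallskip
\emph{Step 2: closed trajectories.} Put $T=3t_0+1$. Consider closed trajectories $W=(W_i)_{i\in\mathbb Z/T}$ of $Q$, with weights $Q(W)=\prod_iQ(W_i,W_{i+1})$. A step along an arc is called a \emph{move}. If $W$ makes at least one move, then omitting the holding steps gives a closed walk in $\C$. Call $W$ good if this walk is a good cycle. For an arc $a=(x,y)$ put
$$\tilde h(a)=2\|h\|\sum_{W\text{ good},\ (W_0,W_1)=a}Q(W).$$
Weights and goodness are invariant under rotation of time. So $\tilde h$ is $2\|h\|/T$ times the $Q$-weighted sum of the indicator vectors of the good trajectories, and $\tilde h\in\mathcal K$.

Without the restriction to good $W$, the same expression equals $h(a)Q^{T-1}(y,x)/\nu(x)$. By (\ref{mix}) this is within $h(a)/10$ of $h(a)$. It remains to show that the other trajectories contribute at most $h(a)/10$.

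\smallskip
\emph{Step 3: trajectories which are not good.} Call two fans \emph{close} if they contain vertices at distance at most $8$ in $L_Z(v)$. By (a), a fan is close to at most $16\Delta^3\Lambda$ fans.

Let $W$ make a move and not be good. Its fans concatenate to a closed walk in $L_{X'}(v)$ which either repeats a vertex or is not convex. By (b), there are two positions on this walk which are more than $g$ apart in both directions, and whose vertices are at distance at most $8$ in $L_Z(v)$. So for some times $i,j$ the fans $W_i,W_j$ are close, and there are at least $g/4$ moves between them in both directions.

Fix $i$ and $j$. They cut the time interval $[1,T]$ into at most three parts, one of which has length at least $t_0$. Sum over the states inside that part, and use the upper bound in (\ref{mix}). What remains is at most $1.1$ times a probability for the stationary chain $Q$, run on a time interval containing $0$, $1$ and representatives of $i$ and $j$. It is the probability that $(W_0,W_1)=a$, and that $W_i,W_j$ are close and separated by at least $g/4$ moves.

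The event $(W_0,W_1)=a$ has probability $h(a)/(2\|h\|)$. Condition on it, and on the set of holding times. The moves after time $1$ then follow $P$, and those before time $0$ independently follow its time reversal.

Of the moves between $i$ and $j$, at least $r_0$ lie after time $1$ or at least $r_0$ lie before time $0$. In the first case condition also on the earlier of the two states. By (\ref{heat}), the later state is close to it with probability at most $C\Lambda\exp(-g/C)$. The second case is symmetric.

Summing over $i$ and $j$, the trajectories which are not good contribute at most
$$C\,T^2\Lambda\exp(-g/C)\,h(a)\le C(\log m)^6\Lambda\exp(-g/C)\,h(a).$$
By (c) this is at most $h(a)/10$ if $\theta$ is small. This proves (\ref{approx}).
\end{proof}

\subsection{Gluing the surface}

\begin{lemma}\label{glue}
There is a convex surface $S\to Z$ with $\chi(S)<0$.
\end{lemma}

\begin{proof}
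\emph{Step 1: annuli.} A \emph{zigzag} is a sequence of vertices $x_i$ in which any three consecutive terms span a face of $X'$ and $x_{i+3}\ne x_i$. Five-term zigzags $(x_0,\dots,x_4)$ correspond bijectively to fans $(x_0,x_1,x_3,x_4)$ at $x_2$.

Regard such a zigzag as an arc from $(x_0,\dots,x_3)$ to $(x_1,\dots,x_4)$, with the weight $w$ of its fan. The weights entering and leaving $(x_0,\dots,x_3)$ both sum to $1/(\deg(x_1x_2)-1)$. So $w$ is a rational circulation, and it decomposes into directed cycles. Hence there are an integer $N$ and a finite family of cyclic zigzags in which each fan $F$ occurs exactly $Nw(F)$ times. After running through each zigzag eight times and changing $N$, we may assume that their lengths are even and at least $8$.

A cyclic zigzag of length $2q$ gives an annulus with vertices $i\in\mathbb Z/2q$ and triangles $\{i,i+1,i+2\}$, mapped to $X'$ by $i\mapsto x_i$. Its boundary edges are the pairs $\{i,i+2\}$. Let $A$ be the disjoint union of these annuli. Every ordered face occurs $N$ times as $(x_i,x_{i+1},x_{i+2})$. So for each face $\sigma$ of $X'$ and each edge $e\subset\sigma$, exactly $2N$ boundary edges of $A$ lie over $e$ with their triangle over $\sigma$.

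Each vertex of $A$ is on the boundary and lies in three triangles. A \emph{sector} is a vertex of $A$ together with one of the two directions of passing through these triangles. A sector begins at one boundary edge, ends at another, and maps to a fan. Since $w$ is invariant under reversal, each fan $F$ is the image of exactly $2Nw(F)$ sectors.

\smallskip
\emph{Step 2: wheels.} For every $v$ fix a decomposition of $\mu$ as in Lemma \ref{cycles}. A \emph{wheel} at $v$ is a cyclic sequence of sectors whose fans form a good cycle of $\Omega_v$. Divide the coefficient of each good cycle equally among the wheels over it.

Suppose two sectors map to the ends of an arc $F\to F'$, and $F,F'$ meet along the edge $e$ of $X'$. The total weight of the wheels in which the first sector is followed by the second is, by (\ref{mu}),
\begin{equation}\label{junction}
\frac{\mu(F,F')}{2Nw(F)\cdot2Nw(F')}=\frac1{4N^2(\deg e-1)} .
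\end{equation}

At a junction between consecutive sectors of a wheel, two boundary edges $\beta,\beta'$ of $A$ meet. They lie over the same edge $e=uv$, and their triangles lie over different faces. Call the unordered pair $\{\beta,\beta'\}$ the \emph{type} of the junction. By (\ref{junction}), every pair of this kind occurs with weight $1/(2N^2(\deg e-1))$ in the wheels at $u$, and with the same weight in the wheels at $v$.

Multiply all weights by a common denominator $M$, and take the resulting number of copies of each wheel. For each type, match its junctions at $u$ bijectively with its junctions at $v$.

Now take a polygon for each wheel, whose sides correspond alternately to the sectors and the junctions. Join each matched pair of junctions by a band. Attach it so that one free side of the band connects the two sectors adjacent to $\beta$, and the other connects the two sectors adjacent to $\beta'$. This gives a compact surface $\Sigma$ and a covering map $\partial\Sigma\to\partial A$.

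A boundary edge $\beta$ over $e$ has $2N(\deg e-1)$ possible partners $\beta'$. So the covering has the same degree $M/N$ over every point of $\partial A$. Each wheel has at least three sectors, so every component of $\Sigma$ has negative Euler characteristic.

\smallskip
\emph{Step 3: closing up.} Let the boundary circles of $\Sigma$ cover circles of $\partial A$ with degrees $k_1,k_2,\dots$. Take a large common multiple $d$ of these numbers, and cap the $i$-th circle by a disc with a cone point of order $d/k_i$. For large $d$ each resulting closed orbifold has negative Euler characteristic. It is therefore finitely covered by a surface \cite[\S2]{Sc}.

Remove the preimages of the caps, and take disjoint copies to equalise the degrees over the components of $\Sigma$. We obtain a finite cover $\hat\Sigma\to\Sigma$ of constant degree in which every boundary circle covers a circle of $\partial A$ with degree exactly $d$. The number of boundary circles of $\hat\Sigma$ over a circle of $\partial A$ is then a constant $k$.

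Take $k$ copies of the $d$-fold cyclic cover of each annulus of $A$. Glue their boundaries to $\partial\hat\Sigma$ by isomorphisms of covers. Finally shrink the polygons of $\hat\Sigma$ to points and its bands to edges.

The result is a closed surface made of the triangles of the annuli, with a map to $X'$. The link of each vertex is the concatenation of the fans of one wheel. So it maps isomorphically onto a convex cycle of length greater than $g$. In particular there are no loops or multiple edges, and the surface is simplicial. All its vertices have degree greater than $6$, so any component $S$ has $\chi(S)<0$.
\end{proof}

Apply Lemma \ref{inj} to $S$, or to its orientation cover if $S$ is not orientable. This completes the proof of Theorem \ref{crit}. \qed

\section{Proof of Theorem \ref{res}}\label{secres}

We first find a large subcomplex of $Y$ in which edges of degree two rarely form long chains. We then show that a few deletions cannot start a long collapse in it. The use of a branching process to find cores follows \cite{R} and \cite{AL}.

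A \emph{thin gallery} of length $r$ in a set of faces is a sequence $\sigma_0,e_1,\sigma_1,\dots,e_r,\sigma_r$ in which $e_i$ has degree two, $\sigma_{i-1}$ and $\sigma_i$ are its two faces, and $e_i\ne e_{i+1}$. Given $\ell_0$, call a face \emph{defective} if it has a free edge or starts a thin gallery of length $\ell_0$.

\begin{lemma}\label{thick}
For $c>\gamma_2$ there are $\ell_0$ and $\rho>0$ with the following property. For every $\varepsilon>0$, a.a.s.\ $Y\in Y(n,c/n)$ contains a set $X_0$ of at least $\rho n^2$ faces, of which at most $\varepsilon n^2$ are defective in $X_0$.
\end{lemma}

\begin{proof}
By (\ref{gamma}), the function $1-\exp(-cx^2)-x$ has a positive maximum $\eta$ on $[0,1]$. It is attained at an interior point $x$, where $2cx\exp(-cx^2)=1$. Put
$$q_\lambda(y)=1-\exp(-\lambda)(1+\lambda-cy^2).$$
For $\lambda=cx^2$, the function $q_\lambda(y)-y$ decreases on $[0,x]$ and equals $\eta$ at $x$. Also $q_\lambda(y)$ increases in $y\ge0$, and it increases in $\lambda$ for $\lambda\ge cy^2$. Hence
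\begin{equation}\label{q}
q_\lambda(y)\ge\min(y,x)+\eta\qquad(\lambda\ge cx^2,\ y\ge0).
\end{equation}

Let $M=\lceil1/\eta\rceil$. We define properties of an edge of the Poisson tree which depend only on its descendants. A child face is said to have a property if both its child edges have it. The property $\A_0$ always holds. Given $\A_t$, let $\A_{t,0}$ never hold. Let $\A_{t,j+1}$ hold if the edge has at least two child faces with $\A_t$, or has a child face with $\A_{t,j}$. Put $\A_{t+1}=\A_{t,M}$.

By induction these events increase with $j$ and decrease with $t$. In particular $\A_{t,j}\subset\A_t$ for $j\le M$. Let $x_t$ and $y_j$ be the probabilities of $\A_t$ and $\A_{t,j}$. For $j<M$ we then have $y_{j+1}=q_{cx_t^2}(y_j)$. If $x_t\ge x$, then (\ref{q}) gives $x_{t+1}=y_M\ge x$. So $\A_\infty=\bigcap_t\A_t$ has probability at least $x$.

An edge has finitely many descendants at each depth. So $\A_\infty=\A_{\infty,M}$, where $\A_{\infty,j}$ is defined from $\A_\infty$ by the same rule.

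With probability at least $x^3$, all three edges of the root face have $\A_\infty$. In that case form a subtree $K$, starting from the root and including all child faces with $\A_\infty$ of every included edge. Every edge of $K$ has degree at least two in $K$. If the degree is exactly two, then the least $j$ for which $\A_{\infty,j}$ holds drops on passing to either child edge. So a descending chain of edges of degree two has length less than $M$. Thus $K$ has no defective faces for $\ell_0=2M$.

Now consider the process which deletes all defective faces in each round. It never deletes a face of $K$. Indeed, in any set containing $K$, a thin gallery starting at a face of $K$ stays in $K$ and is thin there.

Survival for a fixed number of rounds is a local property. So a.a.s.\ at least $\rho n^2$ faces of $Y$ survive $\lceil c/\varepsilon\rceil$ rounds, where $\rho=cx^3/7$. Since $f_2(Y)\le cn^2$, one of these rounds deletes at most $\varepsilon n^2$ faces. Let $X_0$ be the set of faces present before that round.
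\end{proof}

\begin{proof}[Proof of Theorem \ref{res}]
Put $B=3^{\ell_0}$ and $\xi=1/(16B^2)$. Choose $\tau\in(0,1)$ with $400\,c\,\tau^{\xi}\le1/2$. Put
$$a=\min(\rho/2,\ \tau^2/108),\qquad N=\lfloor an^2\rfloor .$$
Finally choose $\varepsilon<a/(100B^2)$ so small that, for large $n$,
\begin{equation}\label{seeds}
\sum_{s\le2\varepsilon n^2}\frac{(cn^2)^s}{s!}\le\exp(N).
\end{equation}

Let $X_0$ be as in Lemma \ref{thick}. Suppose that deleting some $\varepsilon n^2$ or fewer faces makes $X_0$ collapsible. Call these faces, together with the defective ones, \emph{seeds}. Their number $s$ is at most $2\varepsilon n^2\le N$.

Collapse the rest of $X_0$. Let $\sigma_1,\dots,\sigma_N$ be the first $N$ faces removed, and let $e_i$ be the free edge through which $\sigma_i$ is removed. The edges $e_i$ are distinct. Let $E$ consist of the seeds and the faces $\sigma_i$.

\smallskip
\emph{Step 1: a forest.} Since $\sigma_i$ is not defective, $e_i$ lies in at least one other face of $X_0$. All these other faces are seeds or earlier faces $\sigma_j$. Choose one of them as the \emph{parent} of $\sigma_i$. This makes $E$ a forest rooted at the seeds, in which a face has at most one child through each of its edges. The \emph{apex} of $\sigma_i$ is its vertex outside $e_i$.

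Call $\sigma_i$ \emph{multiple} if $e_i$ has degree at least three in $X_0$, and let $k$ be the number of multiple faces. Following parents from $\sigma_i$ until we reach a seed or a multiple face traces a thin gallery. So this takes fewer than $\ell_0$ steps, and
\begin{equation}\label{one}
N\le B(s+k).
\end{equation}

List $E$ with the seeds first and the other faces in breadth-first order, breaking ties by a fixed rule. Call $\sigma_i$ a \emph{collision} if one of its two edges other than $e_i$ lies in a face earlier in this list.

If $\sigma_i$ is multiple, then $e_i$ lies in two further faces of $E$, neither of which is attached to its parent through $e_i$. The later of the two in the list is a seed or a collision. So if there are $k'$ collisions, then
\begin{equation}\label{two}
k\le3s+2k'.
\end{equation}

\smallskip
\emph{Step 2: rare faces.} Let $U$ be the set of vertices of degree at least $\tau n/3$ in the graph formed by the edges of $E$. The degrees in this graph sum to at most $12N$, so $|U|\le\tau n/3$. Call $\sigma_i$ \emph{rare} if its apex lies in $U$, or if it is a collision and $e_i\cap U=\emptyset$. Given $U$, $e_i$ and the earlier faces of the list, a rare face has at most $\tau n$ possible apexes.

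We claim that a.a.s.\ every forest of this form in $Y$ has at most $\xi N$ rare faces. To specify a forest with more, we choose the following:
\begin{itemize}
\item the set $U$, in at most $2^n$ ways;
\item the seeds, whose expected number of choices in $Y$ is bounded by (\ref{seeds});
\item for each face of the list, the edges through which it has a child, in at most $8^{2N}$ ways in total;
\item the positions of the rare faces, in at most $2^N$ ways;
\item the apexes, in at most $n^N\tau^{\xi N}$ ways.
\end{itemize}
The $N$ further faces are present with probability $(c/n)^N$. So the expected number of such forests is at most $2^n(400\,c\,\tau^\xi)^N\le2^{n-N}$, which tends to zero. This proves the claim.

\smallskip
\emph{Step 3: faces meeting $U$.} Fix a vertex $u$, and let $R_u$ be the number of faces of $E$ containing it. Let $b_u$ count those which are seeds or have apex $u$. The other $R_u-b_u$ are the faces $\sigma_i$ with $u\in e_i$; suppose $k_u$ of them are multiple.

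Each of these edges $e_i$ lies in at least two faces of $E$, and in at least three if $\sigma_i$ is multiple. Each face containing $u$ has two edges at $u$. So $2R_u\ge2(R_u-b_u)+k_u$, that is, $k_u\le2b_u$.

If $u\in e_i$, then the parent of $\sigma_i$ also contains $u$. So the argument for (\ref{one}) gives $R_u\le B(b_u+k_u)\le3Bb_u$. Sum over $u\in U$ and use Step 2. At most $3B(3s+\xi N)$ faces of $E$ meet $U$.

Every collision is rare or meets $U$, so $k'\le\xi N+3B(3s+\xi N)$. Together with (\ref{one}) and (\ref{two}) this gives
$$N\le22B^2s+8B^2\xi N=22B^2s+N/2 .$$
Hence $N\le88B^2\varepsilon n^2$, which contradicts the choice of $\varepsilon$ for large $n$. So a.a.s.\ no deletion of at most $\varepsilon n^2$ faces makes $X_0$ collapsible, and the same then holds for $Y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} L. Aronshtam, N. Linial, \textit{The threshold for $d$-collapsibility in random complexes}, Random Structures Algorithms \textbf{48} (2016), 260--269.

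\bibitem{ALLM} L. Aronshtam, N. Linial, T. {\L}uczak, R. Meshulam, \textit{Collapsibility and vanishing of top homology in random simplicial complexes}, Discrete Comput. Geom. \textbf{49} (2013), 317--334.

\bibitem{BHK} E. Babson, C. Hoffman, M. Kahle, \textit{The fundamental group of random 2-complexes}, J. Amer. Math. Soc. \textbf{24} (2011), 1--28.

\bibitem{Cal} D. Calegari, \textit{Surface subgroups from homology}, Geom. Topol. \textbf{12} (2008), 1995--2007.

\bibitem{CW} D. Calegari, A. Walker, \textit{Random groups contain surface subgroups}, J. Amer. Math. Soc. \textbf{28} (2015), 383--419.

\bibitem{CF} A. E. Costa, M. Farber, \textit{The asphericity of random 2-dimensional complexes}, Random Structures Algorithms \textbf{46} (2015), 261--273.

\bibitem{KM} J. Kahn, V. Markovic, \textit{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012), 1127--1190.

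\bibitem{KVV} R. Kannan, S. Vempala, A. Vetta, \textit{On clusterings: good, bad and spectral}, J. ACM \textbf{51} (2004), 497--515.

\bibitem{KO} S. Kim, S. Oum, \textit{Hyperbolic surface subgroups of one-ended doubles of free groups}, J. Topol. \textbf{7} (2014), 927--947.

\bibitem{LM} N. Linial, R. Meshulam, \textit{Homological connectivity of random 2-complexes}, Combinatorica \textbf{26} (2006), 475--487.

\bibitem{LP} N. Linial, Y. Peled, \textit{On the phase transition in random simplicial complexes}, Ann. of Math. \textbf{184} (2016), 745--773.

\bibitem{LP2} N. Linial, Y. Peled, \textit{Random simplicial complexes: around the phase transition}, in: A Journey Through Discrete Mathematics, Springer, 2017; arXiv:1609.00914.

\bibitem{MW} J. McCammond, D. Wise, \textit{Fans and ladders in small cancellation theory}, Proc. London Math. Soc. \textbf{84} (2002), 599--644.

\bibitem{MP} B. Morris, Y. Peres, \textit{Evolving sets, mixing and heat kernel bounds}, Probab. Theory Related Fields \textbf{133} (2005), 245--266.

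\bibitem{N} A. Newman, \textit{Freeness of the random fundamental group}, J. Topol. Anal. \textbf{12} (2020); arXiv:1601.07520.

\bibitem{R} O. Riordan, \textit{The $k$-core and branching processes}, Combin. Probab. Comput. \textbf{17} (2008), 111--136.

\bibitem{Sc} P. Scott, \textit{The geometries of 3-manifolds}, Bull. London Math. Soc. \textbf{15} (1983), 401--487.

\bibitem{W} H. Wilton, \textit{Essential surfaces in graph pairs}, J. Amer. Math. Soc. \textbf{31} (2018), 893--919.

\end{thebibliography}

\end{document}
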